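\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{Random Surfaces in Seven or More Dimensions\\ are Branched Polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The discretized bosonic string is a random triangulation of the sphere,
with loops and multiple edges allowed, together with a map of its vertices
into $\R^d$ governed by a Gaussian action. Physicists have predicted since the
1980s that for $d>1$ this surface degenerates into a tree. We prove
the prediction for every $d\ge7$. The string susceptibility exponent is
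$1/2$, the scaling limit is the continuum random tree, and the image in
$\R^d$ converges to integrated super-Brownian excursion. The triangulations
have a distributional limit, on which the return probability of simple
random walk is $t^{-2/3+o(1)}$. The proof applies H\"older's inequality to
the three trees of a Schnyder wood. It works for every action that
satisfies an explicit triangle condition.
\end{abstract}

\section{Introduction}

\subsection{Random surfaces}

Benjamini and Schramm \cite{BS} introduced distributional limits of graphs
in order to study diffusion on the random surfaces of quantum gravity.
The uniform triangulation is now well understood. Its distributional limit
exists \cite{AS}, the return probability on the limit is $t^{-1+o(1)}$
\cite{GM}, and the scaling limit is the Brownian sphere \cite{LG}.

The uniform measure is the case $d=0$ of a model of surfaces in $\R^d$,
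proposed in \cite{ADF,Da85,KKM} as a discretization of Polyakov's string.
After the positions of the vertices are integrated out, a triangulation
$T$ has weight $\tau(T)^{-d/2}$, where $\tau$ counts spanning trees.
For $d\le1$ the limit should be Liouville quantum gravity; see
\cite{HY} for recent progress on tree-weighted maps, which correspond to $d=-2$.
For $d>1$ the surface is predicted to collapse to a tree, or
{\bf branched polymer} \cite{ADFO,Ca,Da97,ADJ}. This collapse is the standard
explanation of why sums over random surfaces fail to define a string theory
in physical dimensions.

The evidence for it consists of mean field theory, renormalization group
arguments and simulations; \cite{GHPR,APPS} discuss it from a mathematical
viewpoint. There are rigorous results for related models.
Durhuus, Fr\"ohlich and Jonsson \cite{DFJ} derived the collapse of
hypercubic surfaces from the assumption that a susceptibility diverges.
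Tree limits are known for maps with a sufficiently large reward for each
block \cite{St20,FS,St26}, and for a loop-decorated model of supercritical
Liouville quantum gravity conditioned to be finite \cite{BGS}. For the
weight $\tau^{-d/2}$ itself, we know of no earlier proof in any finite dimension.

\subsection{The triangle condition}

A {\bf triangulation} is a connected graph embedded in the sphere so that
every face has degree three, considered up to orientation preserving
homeomorphism. Loops and multiple edges are allowed, so the duals are all
the connected planar $\varphi^3$ diagrams. A triangulation is {\bf rooted} by
choosing a directed edge, whose tail is the root vertex.

Let $h:\R^d\to[0,1]$ be continuous and even, with $h(0)=1$ and $\int h=1$.
The {\bf weight} of a finite connected graph $G$ is
\[
w(G):=\int\prod_{uv\in E(G)}h(X_u-X_v)\,dX ,
\]
where one vertex is held at the origin and the others range over $\R^d$.
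It does not matter which vertex is held. Keeping only the factors from a
spanning tree shows that $0<w(G)\le1$. Loops do not affect $w$, and
$w$ is multiplicative when two graphs are glued at one vertex.
The {\bf Gaussian action} is $h(z)=e^{-\pi|z|^2}$. In that case
$w=\tau^{-d/2}$, by the matrix-tree theorem.

For $n\ge3$, let $Z_n$ be the total weight of the rooted triangulations
with $n$ vertices. Let $T_n$ be one of them, chosen with probability
$w/Z_n$. Given $T_n$, let $X$ have density proportional to the integrand
above, with the root vertex at the origin. Put
\[
g:=\frac h{1-h},\qquad K:=\int_{\R^d}g^3 .
\]

Let $e$ be a normalized Brownian excursion, and set
$d_e(t,t'):=e(t)+e(t')-2\min_{[t,t']}e$.
The {\bf continuum random tree} is the metric space defined by the
pseudometric $d_e$ on $[0,1]$, with the image of Lebesgue measure. Given $e$, let
$(Y_t)$ be the centered Gaussian process in $\R^d$ with $Y_0=0$ and
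independent coordinates, each having increments of variance $d_e(t,t')$.
Up to a dilation, the occupation measure of $Y$ is
{\bf integrated super-Brownian excursion}, or ISE \cite{Al}.

\begin{theorem}\label{main}
Suppose that $K<27/64$. Then the following hold.
\begin{enumerate}
\item[(i)] $Z_n\sim C\mu^n n^{-3/2}$ for some $C,\mu\in(0,\infty)$.
\item[(ii)] If $o_n$ is a uniform vertex of $T_n$, then $(T_n,o_n)$ has a
distributional limit $(T,o)$. Almost surely, the ball $B(o,r)$ in $T$ has
$r^{2+o(1)}$ vertices, and the probability that simple random walk on $T$
started at $o$ is at $o$ at time $t$ satisfies
\[
p_t=t^{-2/3+o(1)}.
\]
\item[(iii)] For some $\kappa>0$, the set $V(T_n)$, with the metric
$\kappa n^{-1/2}\dist$ and the uniform measure, converges in law to the
continuum random tree in the Gromov--Hausdorff--Prokhorov topology.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{gauss}
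The conclusions of Theorem~\ref{main} hold for $h(z)=e^{-c|z|^\beta}$
whenever $d\ge7\beta/2>0$, where $c$ is fixed by $\int h=1$.
In particular, they hold for the Gaussian action in every dimension
$d\ge7$. In that case, moreover, the measure
$n^{-1}\sum_v\delta_{n^{-1/4}X_v}$ converges in law to a dilation of ISE.
\end{corollary}

\begin{proof}
By scaling, $\int h^m=m^{-d/\beta}\le m^{-7/2}$. Since
$g^3=\sum_{m\ge3}\binom{m-1}2h^m$,
\begin{equation}\label{K7}
K\le K_7:=\sum_{m\ge3}\binom{m-1}2m^{-7/2}
=\frac{\zeta(3/2)-3\zeta(5/2)+2\zeta(7/2)}2 .
\end{equation}
We have $\zeta(3/2)<2.6124$, $\zeta(5/2)>1.3414$ and $\zeta(7/2)<1.1268$.
Hence $K_7<0.421<27/64$. The statement about ISE is proved at the end of
Section~2.
\end{proof}

\noindent{\bf Remarks}.
In the language of physics, the string susceptibility exponent is $1/2$,
the spectral dimension is $4/3$, and the intrinsic and extrinsic Hausdorff
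dimensions are $2$ and $4$. These are the predicted values \cite{ADJ}.
The range $d\ge7$ includes the critical dimension $26$ of the bosonic string.
Section~\ref{real} extends Theorem~\ref{main} to the weights
$\tau^{-d/2}$ for all real $d\ge7$.

When the action is the total edge length ($\beta=1$), the corollary covers
every $d\ge4$. When $\beta=1/2$, it covers every $d\ge2$.

In the dual picture, $K$ is the triangle diagram of $\varphi^3$ theory with the
massless propagator $g$. The hypothesis is thus analogous to the triangle
condition of Aizenman and Newman \cite{AN} for percolation.

The theorem falls short of the full prediction. For the Gaussian action,
$K$ is infinite when $d\le6$. Also, the proof makes essential use of loops.

\begin{problem}
Prove the conclusions of Theorem~\ref{main} for the Gaussian action in
dimensions $2\le d\le6$.
\end{problem}

The theorem is proved in Section~2. Section~3 treats nonintegral $d$ and
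discusses the limits of the method.

\section{Branching}

A triangulation falls apart along its loops into a tree of pieces, and its
weight is the product of the weights of the pieces. The main task is to show
that at the critical point large pieces are exponentially rare.
This is Proposition~\ref{sub}. The passage from there to
Theorem~\ref{main} follows known arguments for tree-like structures
\cite{PSW,St20,DJW}.

We assume throughout that $K<27/64$. Since $g\le2h$ where $h\le1/2$, and
$g\ge1$ elsewhere, both $\int g$ and
\[
J:=\int g^2
\]
are finite.

A {\bf cap} is a triangulation of a disk whose boundary is a single loop.
The vertex on this loop is its {\bf base}, and the number of other vertices
is its {\bf size}. Every cap has size at least $1$. Let
\[
A(x):=\sum_{L\text{ a cap}}w(L)\,x^{\operatorname{size}(L)},
\]
and let $\rho$ be the radius of convergence of $A$. The number of caps of size $n$
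is at most exponential in $n$, and $w\le1$, so $\rho>0$.

A {\bf band} is a triangulation of a $2$-gon with two distinct, ordered
boundary vertices, called its {\bf poles}. A single edge counts as a
degenerate band. If we erase everything inside the outermost loops of a band,
we obtain a {\bf hollow} band, whose empty loops are called {\bf holes}.
For a hollow band $N$, let $v(N)$ be the number of vertices other than the
poles and let $j(N)$ be the number of holes. If $N$ is not degenerate, let
$N^\circ$ be $N$ with one boundary edge deleted. Define
\[
W(x,y):=\sum_N w(N)\,x^{v(N)}y^{j(N)},\qquad
W^\circ(x,y):=\sum_{N\text{ nondegenerate}} w(N^\circ)\,x^{v(N)}y^{j(N)} .
\]

Consider the triangle next to the boundary loop of a cap. If its third corner
is at the base, its other two sides are loops, each bounding a cap.
Otherwise these two sides bound a band, which is degenerate if they are
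the same edge. A band is a hollow band with a cap in each hole.
Since $w$ is multiplicative,
\begin{equation}\label{capeq}
A=A^2+x\,W(x,A).
\end{equation}

\begin{prop}[The pieces are subcritical]\label{sub}
We have $\rho\le1/4$ and $\alpha:=A(\rho)\le1/2$. The series $W$ and
$W^\circ$ converge at some point $(x,y)$ with $x>\rho$ and $y>\alpha$, and
\begin{equation}\label{crit}
2\alpha+\rho\,\partial_yW(\rho,\alpha)=1 .
\end{equation}
\end{prop}

The proof rests on the following estimate, which is proved below.

\begin{lemma}\label{bands}
If $x,y>0$ satisfy
\begin{equation}\label{region}
xK\le\frac{27}{256}\qquad\text{and}\qquad 2y+\frac{32}{27}\,xJ\le1,
\end{equation}
then $W(x,y)$ and $W^\circ(x,y)$ are at most $\int g$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{sub}]
Let $0<x<\rho$. All the series in \eqref{capeq} have nonnegative
coefficients, so differentiation gives
$A'\ge\bigl(2A+x\,\partial_yW(x,A)\bigr)A'$, where $0<A'<\infty$.
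Also $W\ge1$, so $x\le A-A^2\le1/4$. Letting $x\uparrow\rho$, we obtain
$\rho\le1/4$, $\alpha\le1/2$ and
\begin{equation}\label{apriori}
2\alpha+\rho\,\partial_yW(\rho,\alpha)\le1 .
\end{equation}

Among the hollow bands are those made of $\ell$ parallel edges, with a hole
attached to either pole between each two consecutive edges. They contribute
$\sum_{\ell\ge1}(2y)^{\ell-1}\int h^\ell$ to $W$. Put $u:=2\alpha$ and
\[
f(u):=\sum_{\ell\ge2}(\ell-1)u^{\ell-2}\int h^\ell=\int\frac{h^2}{(1-uh)^2}.
\]
Then \eqref{apriori} gives
\begin{equation}\label{gap}
1-u\ge2\rho f(u).
\end{equation}
The function $f$ is convex on $[0,1]$, with $f(1)=J$ and $f'(1)=2K$.

We claim that $1-u>\frac{32}{27}\rho J$. If not, then, since $\rho K<27/256$,
\[
J-f(u)\le2K(1-u)\le\frac{64}{27}\,\rho K J\le\frac J4 .
\]
Now \eqref{gap} gives $1-u\ge\frac32\rho J>\frac{32}{27}\rho J$, a
contradiction.

Thus both inequalities in \eqref{region} hold strictly at $(\rho,\alpha)$.
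By Lemma~\ref{bands}, $W$ and $W^\circ$ converge at a point beyond
$(\rho,\alpha)$ in both coordinates. If \eqref{apriori} were strict,
the implicit function theorem applied to \eqref{capeq} would continue $A$
analytically to a neighborhood of $\rho$. This is impossible by Pringsheim's
theorem, so \eqref{crit} holds.
\end{proof}

Lemma~\ref{bands} requires two classical facts about {\bf simple}
triangulations, those without loops or multiple edges. We regard the face on
the right of the root edge as the outer face, and we include the single
triangle. First, Tutte \cite{Tu} showed that the number $t_i$ of rooted
simple triangulations with $i$ inner vertices satisfies
$\sum_it_iz^i=(1-2\theta)/(1-\theta)^3$, where $z=\theta(1-\theta)^3$ and
$0\le\theta\le1/4$. Taking $\theta=1/4$ gives
\begin{equation}\label{tutte}
\sum_{i\ge0}t_i\Bigl(\frac{27}{256}\Bigr)^i=\frac{32}{27}.
\end{equation}
Second, Schnyder \cite{Sch} showed that the $3i$ inner edges of a simple
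triangulation can be partitioned into three trees, each of which spans the
inner vertices together with one outer vertex.

\begin{lemma}\label{holder}
Let $\Delta$ be a simple triangulation with $i$ inner vertices. For any
positions of the three outer vertices,
\[
\int\prod_{\text{inner edges }uv}g(X_u-X_v)\,dX\le K^i,
\]
where the integral is over the positions of the inner vertices.
\end{lemma}

\begin{proof}
Let $S_1,S_2,S_3$ be Schnyder's trees. By H\"older's inequality, the integral
is at most
\[
\prod_{a=1}^3\Bigl(\int\prod_{uv\in S_a}g(X_u-X_v)^3\,dX\Bigr)^{1/3}.
\]
Each of these three integrals equals $K^i$, as one sees by integrating out
the leaves of $S_a$ one at a time.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bands}]
The {\bf width} of a band is the number of edges joining its poles $p$ and $q$.
These edges cut a band of width $\ell$ into a sequence of $\ell-1$ {\bf cells}.
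A cell is a nondegenerate band in which only the two boundary edges join
$p$ to $q$. There are two kinds of cells, distinguished by the triangle next
to the first boundary edge.

If the third corner of this triangle is $p$ or $q$, then its other sides
are the second boundary edge and a loop. The cell consists of this triangle
and a cap. There are two hollow cells of this kind.

Otherwise, call the cell {\bf proper}. We use the standard decomposition of a
proper cell into a simple core and bands. Glue the two boundary edges into one
root edge, to which no other edge is parallel. Define the inside of a loop or
$2$-cycle to be the side away from the root edge. The triangle just outside an
outermost loop has as its other sides two distinct parallel edges that are not
loops, so every loop lies inside a $2$-cycle. Two $2$-cycles with different
pairs of endpoints cannot cross. Hence the maximal regions bounded by
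$2$-cycles have disjoint interiors, and collapsing each to an edge leaves a
rooted simple triangulation $\Delta$. Conversely, replacing each nonroot edge
of any such $\Delta$ by a band gives a proper cell, and each proper cell arises
exactly once. Hollow cells correspond to hollow bands.

For a hollow cell $C$, let $w_z(C)$ be the integral of $\prod h(X_u-X_v)$ over
the positions of the vertices other than the poles, with $X_p=0$ and $X_q=z$.
Here the two boundary edges are omitted from the product. Set
\[
\Theta_m(z):=\sum_{C:\,v(C)\le m}w_z(C)\,x^{v(C)}y^{j(C)} .
\]
We prove by induction that $\Theta_m\le1$ everywhere. To begin,
$\Theta_0=2y\le1$.

Suppose that $\Theta_m\le1$. Then the hollow bands with $v\le m$, whose poles
are held at displacement $z$, contribute in total at most
\[
\sum_{\ell\ge1}h(z)^\ell\,\Theta_m(z)^{\ell-1}\le g(z).
\]
In a proper cell with $v\le m+1$, every band attached to the core has $v\le m$.
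Thus summing over these bands places a factor of at most $g$ on each nonroot
edge of the core $\Delta$. Integrate first over the inner vertices of
$\Delta$, using Lemma~\ref{holder}, and then over the position $z'$ of its
third outer vertex. This gives
\[
\Theta_{m+1}(z)\le2y+x\sum_{i\ge0}t_i(xK)^i\int g(z')\,g(z'-z)\,dz'
\le2y+\frac{32}{27}\,xJ\le1,
\]
by \eqref{tutte}, the Cauchy--Schwarz inequality and \eqref{region}.

Therefore $\Theta:=\lim_m\Theta_m\le1$. Finally,
\[
W=\sum_{\ell\ge1}\int h^\ell\,\Theta^{\ell-1}\le\int g,\qquad
W^\circ=\sum_{\ell\ge2}\int h^{\ell-1}\Theta^{\ell-1}\le\int g.\qedhere
\]
\end{proof}

We next encode $T_n$ by a Galton--Watson tree. Equation \eqref{capeq} can be
rewritten as
\[
A=\Phi(x,A),\qquad \Phi(x,y):=\frac{x\,W(x,y)}{1-y},
\]
which has the following meaning. Start at the boundary loop of a cap. As long
as the triangle inside the current loop is bounded by three loops, empty its
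right inner loop and pass to its left inner loop. After $r\ge0$ steps we reach
a triangle bordering a band, and we hollow this band to obtain $N$. Call the
resulting map a {\bf node}. As a graph it is $N$ with some extra loops, so its
weight is $w(N)$. It has $k:=v(N)+1$ vertices besides its base, and
$j:=r+j(N)$ holes. Repeating the construction in each hole identifies caps with
finite plane trees of nodes. A node with $j$ holes has $j$ children, and the
size of the cap is $\sum k$.

Define a measure on nodes $\xi$ by
\[
\nu(\xi):=w(\xi)\,\rho^{k(\xi)}\alpha^{j(\xi)-1}.
\]
Equations \eqref{capeq} and \eqref{crit} say that $\Phi(\rho,\alpha)=\alpha$
and $\partial_y\Phi(\rho,\alpha)=1$. So $\nu$ is a probability measure under
which $j$ has mean $1$. By Proposition~\ref{sub}, $k+j$ has an exponential
moment. The variance $\sigma^2$ of $j$ is positive, since $j=0$ is possible.
A {\bf $\nu$-tree} is the Galton--Watson tree whose nodes are independent with
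law $\nu$. It is almost surely finite, and it encodes the cap $L$ with
probability $w(L)\rho^{\operatorname{size}(L)}/\alpha$. Let $\pi_n$ be the
probability that its size is $n$.

We use the smooth implicit function theorem \cite[Theorem VII.3]{FlS} in the
following form. Suppose that $A=\Phi(x,A)$ and $A(0)=0$, where $\Phi$ has
nonnegative coefficients, is divisible by $x$ and is nonlinear in $y$.
Suppose that $\Phi=y$ and $\partial_y\Phi=1$ at a positive point $(\rho,\alpha)$
interior to its domain of convergence, and that $[x^n]A>0$ for all $n\ge1$.
Then $[x^n]A$ is asymptotic to a positive constant times $\rho^{-n}n^{-3/2}$.
All the hypotheses hold here, and therefore
\begin{equation}\label{pin}
\pi_n\sim c_0\,n^{-3/2},\qquad c_0>0.
\end{equation}

Let $\pi^{*j}$ be the law of the total size of $j$ independent $\nu$-trees.
It is a standard consequence of \eqref{pin} that
\begin{equation}\label{bigjump}
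\pi^{*j}_n\sim j\,\pi_n\quad\text{for fixed }j,\qquad
\pi^{*j}_n\le Cj^{5/2}n^{-3/2}\quad\text{for all }j,n\ge1.
\end{equation}
The bound holds because one of the trees must have size at least $n/j$.
For fixed $j\ge1$, conditionally on total size $n$, the combined size of all
but the largest tree is tight as $n\to\infty$.

To pass from caps to the sphere, double the root edge of a rooted
triangulation, and insert a boundary loop at the root vertex between the two
copies. For $n\ge3$ this is a bijection onto the caps of size $n-1$; see
\cite[Section 2.1]{CLG}. It affects only the weight of the first node.
Give that node the weight $w^\circ:=w(N)$ if $r\ge1$, and $w^\circ:=w(N^\circ)$
if $r=0$. The case where $r=0$ and $N$ is degenerate does not occur.
Let $\nu^\circ$ be the probability measure proportional to
$w^\circ\rho^k\alpha^j$. By Proposition~\ref{sub}, it is well defined and
$k+j$ has an exponential moment under it. A {\bf $\nu^\circ$-tree} has a first
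node with law $\nu^\circ$, and independent $\nu$-trees in the holes of that node.
Then $T_n$ is encoded by a $\nu^\circ$-tree conditioned to have size $n-1$.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The partition function.}
Let $\pi_n^\circ$ be the probability that a $\nu^\circ$-tree has size $n$.
Then $Z_n\rho^{n-1}$ is a constant multiple of $\pi^\circ_{n-1}$.
By \eqref{bigjump} and dominated convergence,
\begin{equation}\label{pio}
\pi^\circ_n=\sum_\xi\nu^\circ(\xi)\,\pi^{*j(\xi)}_{n-k(\xi)}
\sim\E_{\nu^\circ}[j]\;\pi_n .
\end{equation}
Here the terms with $k>n/2$ are exponentially small. This proves (i), with
$\mu=1/\rho$.

\medskip\noindent\emph{The distributional limit.}
Fix a possible configuration $F$ of the first $m$ generations of a
$\nu^\circ$-tree. Let $q_F$ be its probability, $k_F$ its size, and $j_F$ its
number of unfilled holes. Given total size $n$, its probability is
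\[
q_F\,\pi^{*j_F}_{n-k_F}/\pi_n^\circ\longrightarrow q_F\,j_F/\E_{\nu^\circ}[j].
\]
These limits form the law of Kesten's tree. It has an infinite {\bf spine} of
independent nodes. The first has law $\nu^\circ$ biased by $j$, and the others
have law $\nu$ biased by $j$. The spine continues through a uniformly chosen
hole of each spine node, and the other holes contain independent $\nu$-trees,
called {\bf side trees}. Let $(T,o)$ be the corresponding infinite rooted graph.

Let $z_m$ be the base of the spine node at depth $m$, so $z_0=o$. Consecutive
nodes meet in a single vertex. Hence both the graph distance and the effective
resistance $R$ add along the spine. After the first step, their increments are
i.i.d.\ and have exponential moments. Their means, $a$ and $b$ respectively,
are positive, because a hole can be attached to a vertex other than the base.
Thus, almost surely,
\begin{equation}\label{lln}
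\dist(o,z_m)\sim am,\qquad R(o,z_m)\sim bm .
\end{equation}
In particular, each ball of $T$ is determined by finitely many generations.
It follows that $T_n$, seen from its root vertex, converges to $(T,o)$.

The law of $T_n$ is invariant under moving the root to a uniform directed edge.
There are $6n-12$ directed edges. So rooting at a uniform vertex multiplies the
law by $(6n-12)/(n\deg o)$, and the distributional limit in (ii) is the law of
$(T,o)$ multiplied by $6/\deg o$. It therefore suffices to prove the almost sure
statements for $(T,o)$.

\medskip\noindent\emph{Volume growth.}
Let $H_m$ be the finite subgraph of $T$ formed by the first $m$ spine nodes
and their side trees. The number of these side trees is asymptotic to
$\sigma^2m$. By \eqref{pin}, a side tree has size at least $t$ with probability
of order $t^{-1/2}$. By Kolmogorov's estimate for critical branching processes,
it has height at least $t$ with probability $O(1/t)$. The nodes of the
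successive side trees, read in depth-first order, are i.i.d.\ with exponential
tails. The Borel--Cantelli lemma now shows that almost surely:
\begin{itemize}
\item $|V(H_m)|=m^{2+o(1)}$;
\item the side trees in $H_m$ have height at most $m^{1+o(1)}$;
\item every node in $H_m$ has $O(\log m)$ vertices.
\end{itemize}
Therefore $H_m\subset B(o,m^{1+o(1)})$. On the other hand,
$B(o,r)\subset H_m$ whenever $\dist(o,z_m)>r$. With \eqref{lln}, this gives
$|B(o,r)|=r^{2+o(1)}$.

\medskip\noindent\emph{Return probabilities.}
For $t\ge2$, put $\Gamma(t):=\sum_{i\ge0}p_i(1-1/t)^i$. The variational formula
for the resolvent states that
\[
\frac{\deg o}{\Gamma(t)}=\min_{\phi(o)=1}\Bigl\{\Bigl(1-\frac1t\Bigr)
\sum_{uv\in E(T)}\bigl(\phi(u)-\phi(v)\bigr)^2
+\frac1t\sum_v\deg(v)\,\phi(v)^2\Bigr\}.
\]
Take for $\phi$ the voltage that equals $1$ at $o$ and vanishes at $z_m$ and
outside $H_m$. By Euler's formula, $H_m$ has at most $3|V(H_m)|$ edges. So the
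minimum is at most $1/R(o,z_m)+6|V(H_m)|/t$.

For a lower bound, consider any $\phi$ with $\phi(o)=1$. If $\phi\ge1/2$ on
$B(o,m)$, the second sum is at least $|B(o,m)|/4$. Otherwise, Cauchy--Schwarz
along a geodesic shows that the first sum is at least $1/(4m)$.
Choosing $m=\lceil t^{1/3}\rceil$ in both bounds gives
\[
\Gamma(t)=t^{1/3+o(1)} .
\]

By the spectral theorem, $p_{2i}$ is nonincreasing and $p_{2i+1}\le p_{2i}$.
Thus $t\,p_{2t}\le C\,\Gamma(t)$, so $p_{2t}\le t^{-2/3+o(1)}$.
For $\delta>0$ we also have
\[
\Gamma(t^{1+\delta})\le\sum_{i<2t}p_i+t^{1+\delta}p_{2t}
\le C\,\Gamma(t)+t^{1+\delta}p_{2t}.
\]
Hence $p_{2t}\ge t^{-2(1+\delta)/3+o(1)}$, and $\delta$ is arbitrary.
Since $o$ lies on a triangle, $p_3>0$, and the inequalities
$p_3\,p_{2t}\le p_{2t+3}\le p_{2t}$ take care of odd times. This proves (ii).

\medskip\noindent\emph{The scaling limit.}
By \eqref{bigjump} and \eqref{pio}, one hole of the first node contains all but
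a tight number of the vertices of $T_n$. Given its size, the cap in that hole is
encoded by a $\nu$-tree conditioned on that size. So it is enough to treat a
$\nu$-tree conditioned to have size $n$. By \eqref{pin}, we may discard any
event whose unconditioned probability is $o(n^{-3/2})$.

In depth-first order, the nodes of a $\nu$-tree form an initial segment
$\xi_1,\dots,\xi_M$ of an i.i.d.\ sequence. If the size is $n$, then $M\le n$.
By the exponential tails, we may assume that $k(\xi_i)+j(\xi_i)\le C\log n$ for
all $i\le n$. Let $\psi$ be $k$, or $j^2$, or the indicator that $j$ takes a
given value. All moments of $\psi$ are finite, so by the inequalities of Doob
and Rosenthal we may also assume that
\begin{equation}\label{sums}
\max_{m\le n}\Bigl|\sum_{i\le m}\psi(\xi_i)-m\,\E_\nu\psi\Bigr|\le n^{2/3}.
\end{equation}
In particular $M\sim n/\E_\nu k$, and the empirical offspring distribution
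converges, together with its second moment, to that of $\nu$.

The probability that a $\nu$-tree has a given shape and has size $n$ depends
only on the multiset of offspring numbers. Given this multiset, the shape is
therefore uniform. We apply the following theorem of Broutin and Marckert
\cite{BM}. Consider uniform plane trees with $M\to\infty$ vertices and
prescribed offspring numbers, all $o(\sqrt M)$. If the empirical offspring
distribution converges, with its variance, to a law of mean $1$ and variance
$\sigma^2\in(0,\infty)$, then the depth-first height function, divided by
$\sqrt M$ and parametrized by $[0,1]$, converges in law to $2e/\sigma$ in the
uniform topology. In particular, our tree has height at most $n^{3/5}$ with
probability tending to $1$.

For a node $\xi$, let $D(\xi)$ be the graph distance from the base of the first
node to the base of $\xi$. In an unconditioned $\nu$-tree, the expected number
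of nodes at depth $m$ with $|D-am|>n^{1/3}$ equals the probability that a sum of
$m$ independent spine increments differs from $am$ by more than $n^{1/3}$.
For $m\le n^{3/5}$, this is at most $C\exp(-cn^{1/15})$. We may thus assume that
\[
|D(\xi)-a\operatorname{depth}(\xi)|\le n^{1/3}\quad\text{for every node }\xi.
\]
Suppose that vertices $v,v'$ lie in nodes $\xi,\xi'$ whose last common ancestor
is $\eta$. Since nodes are joined at cut vertices,
\[
\dist(v,v')=D(\xi)+D(\xi')-2D(\eta)+O(\log n).
\]
So $\dist(v,v')$ is $a$ times the tree distance between $\xi$ and $\xi'$, up to
an error $O(n^{1/3})$. The same argument applies to the effective resistance,
with $b$ in place of $a$.

Let $v_0$ be the base of the cap, and list the other vertices as
$v_1,\dots,v_n$, following the depth-first order of the nodes. By \eqref{sums},
$v_{\lceil nt\rceil}$ lies in the node numbered $Mt+o(n)$, uniformly in
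$t\in[0,1]$. Put $\lambda:=2/(\sigma\sqrt{\E_\nu k})$. We conclude that
\begin{equation}\label{joint}
n^{-1/2}\Bigl(\dist(v_{\lceil nt\rceil},v_{\lceil nt'\rceil}),\,
R(v_{\lceil nt\rceil},v_{\lceil nt'\rceil})\Bigr)
\longrightarrow\bigl(a\lambda\,d_e(t,t'),\,b\lambda\,d_e(t,t')\bigr)
\end{equation}
in law, for the uniform topology on $[0,1]^2$. The first coordinate gives (iii),
with $\kappa=1/(a\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gauss}, continued]
For the Gaussian action, given $T_n$, the coordinates of $X$ are independent
centered Gaussian fields that vanish at the root vertex. In each coordinate,
$X_v-X_{v'}$ has variance $R(v,v')/(2\pi)$. Sample any fixed number of
independent uniform vertices. By \eqref{joint}, their positions, multiplied by
$n^{-1/4}$, converge in law to the values of $\sqrt{b\lambda/(2\pi)}\,Y$ at
independent uniform times. Convergence of all such finite samples implies
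convergence in law of the random probability measures from which they are drawn.
\end{proof}

\section{Concluding Remarks}

\subsection{Nonintegral dimensions}\label{real}

The weight $\tau^{-d/2}$ makes sense for real $d$, which then plays the role of
the central charge \cite{APPS}. Theorem~\ref{main} holds for this weight for
every real $d\ge7$. The integral form of $w$ was needed only in
Lemma~\ref{bands} and in the properties of $f$, and we now give the
replacements. Put
\[
s:=d/2,\qquad f(u):=\sum_{\ell\ge2}(\ell-1)u^{\ell-2}\ell^{-s},\qquad
J:=f(1),\qquad K:=K_7 .
\]
Then $f'(1)\le2K$, which is all that the proof of Proposition~\ref{sub} needs.

For a hollow band or cell, let $\hat\tau$ be the number of spanning trees after
its poles are identified. This quantity is multiplicative over the cells of a
band, and a band $N$ of width $\ell$ has $\tau(N)\ge\ell\,\hat\tau(N)$.
Suppose that a proper cell $C$ has core $\Delta$, with $i$ inner vertices, and
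bands $N_\epsilon$ of widths $\ell_\epsilon$ on its nonroot edges $\epsilon$. Then
\[
\hat\tau(C)\ge(\ell'+\ell'')\,\mathcal D(\ell)\prod_\epsilon\hat\tau(N_\epsilon).
\]
Here $\ell'$ and $\ell''$ are the widths on the two nonroot outer edges, and
$\mathcal D(\ell)\ge1$ is the determinant of the Laplacian of $\Delta$ with
conductances $\ell_\epsilon$, restricted to the inner vertices. To see the
inequality, count only those spanning trees that join the third outer vertex to
a pole through one of the two outer bands.

Apply Lemma~\ref{holder} to the Gaussian action in $\R^7$, with all outer
vertices at the origin, and expand $g=\sum_{\ell\ge1}h^\ell$. Summing over the
widths on the inner edges, we get
\[
\sum_\ell\mathcal D(\ell)^{-s}\le\sum_\ell\mathcal D(\ell)^{-7/2}\le K_7^i .
\]
Also $\sum_{\ell',\ell''\ge1}(\ell'+\ell'')^{-s}=J$. The induction in
Lemma~\ref{bands} therefore goes through with the number $\hat\tau(C)^{-s}$ in
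place of the function $w_z(C)$. It gives $W\le\sum_\ell\ell^{-s}<\infty$ and
$W^\circ\le2^sW$. The rest of the proof is unchanged.

\subsection{Lower dimensions}

For the Gaussian action, we bounded the propagator by the massless one,
$g$, whose cube is not integrable when $d\le6$. The proof of
Proposition~\ref{sub} shows that the true propagator keeps a positive mass at
the critical point when $d\ge7$. Using this mass in Lemma~\ref{holder} may lower
the threshold somewhat. We do not expect it to reach $d=2$. Just above $d=1$,
the instability is predicted to appear only at very large scales \cite{Da97},
whereas our criterion is local. Indeed, Corollary~\ref{gauss} gives a branched
polymer even for $d=1$ when $\beta\le2/7$.

\subsection{Triangulations without loops}

Loops enter the proof through the term $A^2$ in \eqref{capeq}, which forces
$\rho\le1/4$, and through the inequality \eqref{gap}. We make no claim about
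loopless or simple triangulations. For those, the behavior at large $d$ is
expected to depend on additional weights attached to the vertex degrees
\cite{BKKM}. A natural case to consider next is that of simple triangulations
with degrees at most $M$, as in \cite{BS}, weighted by $\tau^{-d/2}$.
Their distributional limits are recurrent, by the theorem of Benjamini and
Schramm. It would be interesting to know whether their spectral dimension is
also $4/3$ when $M\ge7$ is fixed and $d$ is large.

\end{document}
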